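\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{gconj}{Goldfeld's Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mfp}{\mathfrak{p}}
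\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\ovT}{\overline{T}}
\newcommand{\ovL}{\overline{\Lambda}}
\newcommand{\ovP}{\overline{\Phi}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dsm}{d_{\textup{sm}}}
\newcommand{\Fr}{\textup{Fr}}
\newcommand{\Nm}{\textup{N}}
\newcommand{\inv}{\textup{inv}}
\newcommand{\lk}{\textup{lk}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator*{\Avg}{\mathbf{E}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[A short proof of Smith's theorem]{A short proof of Smith's theorem on the $2^{\infty}$-Selmer coranks of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smith proved that, for every elliptic curve over $\QQ$, half of the quadratic twists have $2^{\infty}$-Selmer corank $0$ and half have corank $1$. We give a short proof that treats all curves at once and assumes no earlier result on the distribution of Selmer groups. Its main device is to lift Frobenius elements to a free group at random.

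The proof also shows that only $O(H/(\log H)^c)$ of the twists of height at most $H$ have corank greater than $1$, where $c > 0$ depends on the curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/\QQ$ be the elliptic curve $y^2 = x^3 + ax + b$. For a nonzero integer $d$, the quadratic twist $E^d$ is the curve $dy^2 = x^3 + ax + b$. The expected behavior of ranks in this family goes back to Goldfeld.

\begin{gconj}[\cite{Gold79}]
With the nonzero integers $d$ ordered by absolute value, $E^d$ has analytic rank $0$ for half of all $d$ and analytic rank $1$ for half of all $d$.
\end{gconj}

Write $r_{2^{\infty}}(E^d)$ for the $\Z_2$-corank of the $2^{\infty}$-Selmer group of $E^d$. Our purpose is to give a new proof of the following theorem.

\begin{thm}[Smith, {\cite[Theorem 1.1]{Smi25}}]
\label{thm:main}
For every elliptic curve $E/\QQ$ and every integer $r \ge 0$,
\[\lim_{H \to \infty} \frac{\#\{d \in \Z \,:\, 0 < |d| \le H,\ r_{2^{\infty}}(E^d) = r\}}{2H} = \begin{cases} 1/2 & \text{if } r \le 1,\\ 0 & \text{if } r \ge 2.\end{cases}\]
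\end{thm}

The corank bounds the Mordell--Weil rank from above. By Monsky's theorem \cite{Mon96} and modularity \cite{BCDT}, it also satisfies
\begin{equation}
\label{eq:parity}
(-1)^{r_{2^{\infty}}(E^d)} = w(E^d),
\end{equation}
where $w$ is the root number. Smith deduced that Goldfeld's conjecture follows from the conjecture of Birch and Swinnerton-Dyer. Converse theorems that replace this hypothesis have since been announced in \cite{OAI26} and, for corank zero, in \cite{BT26}. They play no role here.

We obtain Theorem \ref{thm:main} from a quantitative statement.

\begin{thm}
\label{thm:bound}
For every elliptic curve $E/\QQ$ there is $c > 0$ such that, for $H \ge 3$,
\[\#\{d \text{ squarefree} \,:\, |d| \le H,\ r_{2^{\infty}}(E^d) \ge 2\} \ll_E \frac{H}{(\log H)^c}.\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Summing over the largest square dividing $d$, we see that the same bound holds without the word ``squarefree''. By \eqref{eq:parity}, it remains to show that $w(E^d)$ has mean zero.

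For odd $n > 0$, put $n^* = (-1)^{(n-1)/2}n$. Every $d \neq 0$ is uniquely $d_0n^*$, where $d_0$ is divisible only by $2$ and bad primes of $E$, and $n$ is divisible by none of these. If $N_0$ is the conductor of $E^{d_0}$, the usual formula for the root number of a twist reads $w(E^d) = w(E^{d_0})\left(\frac{-N_0}{n}\right)$. As a function of $n$, the Jacobi symbol here is one of finitely many nonprincipal Dirichlet characters. So each $d_0$ contributes $O(1)$ to $\sum_{0 < |d| \le H} w(E^d)$, and there are only $(\log H)^{O(1)}$ values of $d_0$.
\end{proof}

\begin{rmk}
The proof in \cite{Smi25} divides elliptic curves into five cases and builds on the two long papers \cite{Smi22a, Smi22b}, which settle two of the cases. For those curves, \cite[Remark 1.3]{Smi22a} bounds the proportion of twists of corank at least $2$ by $\exp(-c(\log\log\log H)^{1/2})$, so Theorem \ref{thm:bound} is sharper. Smith's papers also determine the distribution of $2$-Selmer ranks, and of $2^k$-Selmer ranks for most curves. We neither use nor reprove those distributions.
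\end{rmk}

\subsection{Random words for Frobenius elements}
Up to a bounded amount of data, a Selmer cocycle for $E^d$ is determined by its values on inertia generators at the primes dividing $d$. If we write each Frobenius element as a word in these generators, the local conditions become a matrix $M$ over $\Z_2$. Expanding $M$ by Fox's calculus \cite{Fox53}, one finds that a term involving $k+2$ primes of $d$ is divisible by $2^k$.

The words are far from unique, and we choose them at random. Theorem \ref{thm:symbols} shows that the coefficient attached to $k + 2$ primes is then uncorrelated with every product of functions of $k+1$ of those primes. The proof has two alternatives. After some applications of Cauchy--Schwarz, we must find cancellation in a character of a subgroup of the free group. If the character comes from the Galois group, the large sieve provides it. If not, the random choice of words does. We never have to decide which alternative holds, so we never have to construct a governing field.

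If $r_{2^{\infty}}(E^d) \ge 2$, then $M$ has a suitable left null vector and right null vector modulo every power of $2$. By the equidistribution just described, each further power of $2$ halves the probability that a given pair of vectors survives. We can halve $\gg \log\log H$ times, so a crude upper bound for the number of pairs modulo $2$ is enough. This removes the need for asymptotics of Selmer moments, and with them the division into cases.

\begin{rmk}
Much of the plan is Smith's. From \cite{Smi22a, Smi22b, Smi25} we take grids of twists, favored lattices, cofavored submodules, the use of isogenies and of complex conjugation, and the idea of controlling the $k$th level by varying $k$ primes where the Selmer elements are unramified together with two more. The quantity $\bu M \bs$ in Proposition \ref{prop:halve} stands in for his Cassels--Tate pairing. Section \ref{sec:moment} is a rough form of the moment calculations in \cite{HB94, Kane13, Smi22b}.

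The closest precedent for Theorem \ref{thm:symbols} is the trilinear large sieve for R\'edei symbols of Koymans and Smith \cite{KS24}, which corresponds to $k = 1$. Words for Frobenius elements appear in Koch's presentations \cite{Koch02}, and Morishita used their Fox derivatives to define Milnor invariants of primes and to describe class groups \cite{Mor12}. Random words serve as a heuristic model for tame Galois groups in \cite{BE11}.
\end{rmk}

\subsection{Outline of the paper}
Section \ref{sec:setup} states the standard results we use, proves one lemma about lattices, and cuts the twists into grids. Section \ref{sec:symbols} proves the equidistribution theorem, and Section \ref{sec:matrix} constructs the matrix. We count its null vectors modulo $2$ in Section \ref{sec:moment} and prove Theorem \ref{thm:bound} in Section \ref{sec:final}.

\section{Lattices and grids of twists}
\label{sec:setup}

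Fix $E$. Implied constants depend only on $E$ unless marked otherwise. Cocycles are continuous, and generation of profinite groups is topological.

\subsection{Some Galois cohomology}

\begin{notat}
Let $V$ be the rational $2$-adic Tate module of $E$, with Galois action $\rho$. A \emph{lattice} is a $G_{\QQ}$-stable $\Z_2$-lattice $\Lambda$ of full rank in $V$ or $V^2$, and we put $\ovL = \Lambda/2\Lambda$. The letter $T$ always denotes a lattice in $V$. Up to scaling, the $T$ are Tate modules of curves isogenous to $E$, and there are finitely many of them, by Shafarevich's theorem \cite[IX.6]{Sil09} and the equality $\End_{\QQ} E = \Z$. Each has a perfect Weil pairing $T \times T \to \Z_2(1)$, whose reduction we write as $e: \ovT \times \ovT \to \FF_2$.

Let $K_T$ be the field cut out by $\ovT$; it has degree at most $6$. The module $\ovT$ is free over a Sylow $2$-subgroup of $\Gal(K_T/\QQ)$, so restriction gives an injection
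\begin{equation}
\label{eq:res}
H^1(G_{\QQ}, \ovT) \hookrightarrow \Hom(G_{K_T}, \ovT).
\end{equation}
In particular, a nonzero class is nontrivial at some prime. Only finitely many nonzero classes are unramified outside $2$, $\infty$, and the bad primes of $E$. Adding one such prime for each of them, we get a finite set of places $S_0$ such that, for every $T$,
\begin{equation}
\label{eq:sha}
\text{a class in $H^1(G_{\QQ}, \ovT)$ unramified outside $S_0$ and trivial on $S_0$ is zero.}
\end{equation}
Let $K$ be the field generated by $\sqrt{-1}$, the square roots of the primes in $S_0$, and the fields cut out by all the $T/4T$. It is unramified outside $S_0$. Put $\Delta = \Gal(K/\QQ)$, and fix a representative of each conjugacy class of $\Delta$. Fix also a decomposition group $G_v$ for each $v \in S_0$.
\end{notat}

\begin{notat}
For squarefree $d$, let $S = S(d)$ consist of $S_0$ and the primes dividing $d$, and let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$. Let $\chi_d$ be the character of $\QQ(\sqrt{d})$. We write $V^d$ and $T^d$ for $V$ and $T$ with the action $\rho_d = \chi_d\rho$.

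A \emph{Selmer cocycle} is a cocycle $G_S \to V^d$ whose class at $2$ lies in the $\QQ_2$-span of the Kummer image of $E^d(\QQ_2)$. The classes of Selmer cocycles form a vector space $U$. Those represented by a $T$-valued cocycle form a finitely generated $\Z_2$-module $U_T$ spanning $U$.
\end{notat}

We use the following standard facts. See \cite{BK90} for the first and \cite[I.2.6, I.4.10]{Mil06} for the duality statements.
\begin{itemize}
\item[(F1)] We have $\dim U = r_{2^{\infty}}(E^d)$. The Kummer image at $2$ is isotropic for the cup product, and $H^1(G_v, V^d) = 0$ for $v \ne 2$.
\item[(F2)] Let $A = T^d/2^kT^d$. The image of $H^1(G_S, A)$ in $\bigoplus_{v \in S} H^1(G_v, A)$ is its own annihilator under $\sum_v \inv_v(\,\cdot \cup \cdot\,)$. The kernels of $H^i(G_S, A) \to \bigoplus_{v \in S} H^i(G_v, A)$ for $i = 1$ and $i = 2$ are dual.
\item[(F3)] For $p \notin S_0$, the unramified subgroup of $H^1(G_p, \ovT)$ is its own annihilator. Explicitly, if $\phi$ is unramified, then $\inv_p(\phi \cup \psi) = \frac12 e(\phi(\Fr_p), \psi(\sigma_p))$, where $\Fr_p$ is a Frobenius element and $\sigma_p$ generates tame inertia.
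\end{itemize}

\subsection{Favored lattices}

\begin{defn}
For a lattice $\Lambda$ and $g \in G_{\QQ}$, let $h(\Lambda, g)$ be the dimension of the subspace of $\ovL$ fixed by $g$, and let $\Lambda(g) \subseteq \Lambda$ be the preimage of that subspace. Let $h(\Lambda)$ be the mean of $h(\Lambda, g)$ over $G_{\QQ}$. We call $T$ \emph{favored} if $h(T)$ is maximal among lattices in $V$.

Given a Galois submodule $Q \subseteq \ovT^2$, let $\Lambda_Q \subseteq T^2$ be its preimage. We call $Q$ \emph{cofavored} if $h(\Lambda_Q) = h(T^2)$. Since $4T^2 \subseteq 2\Lambda_Q$, the action on $\ovL_Q$ factors through $\Delta$.
\end{defn}

\begin{lem}
\label{lem:favored}
Let $T$ be favored and let $Q \subseteq \ovT^2$ be a Galois submodule. Then $h(\Lambda_Q) \le h(T^2)$. If $Q$ is cofavored, then
\begin{enumerate}
\item the projection of $\Lambda_Q$ to the second factor is favored, and
\item if $Q = \{(\Gamma\beta, \beta) : \beta \in \ovT\}$ for some $\Gamma \in \End \ovT$, then $\Gamma^2 = \Gamma$.
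\end{enumerate}
\end{lem}
\begin{proof}
Let $T_1$ and $T_2$ be the kernel and image of the second projection on $\Lambda_Q$. The sequence $0 \to \ovT_1 \to \ovL_Q \to \ovT_2 \to 0$ is exact, so
\[h(\Lambda_Q, g) \le h(T_1, g) + h(T_2, g) \quad\text{for all } g.\]
Averaging gives $h(\Lambda_Q) \le 2h(T) = h(T^2)$. If $Q$ is cofavored, then $T_1$ and $T_2$ are favored, and the displayed inequality is an equality for every $g$.

In (2) we have $T_1 = 2T$ and $T_2 = T$. We may assume $\Gamma \ne 0, 1$, so the centralizer of $\Gamma$ is $\FF_2[\Gamma] = \{0, 1, \Gamma, 1 + \Gamma\}$. It contains the reduction of every $\rho(g)$. If $g$ acts trivially on $\ovT$, then by the equality above it acts trivially on $\ovL_Q$. In that case $\frac12(1 - \rho(g))$ preserves $\Lambda_Q$, so its reduction also lies in $\FF_2[\Gamma]$.

Let $\iota$ be the image under $\rho$ of a complex conjugation. Its eigenvalues are $1$ and $-1$. If $\iota$ is trivial on $\ovT$, then $\frac12(1 - \iota)$ reduces to an idempotent of rank one in $\FF_2[\Gamma]$, and so $\Gamma^2 = \Gamma$.

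Otherwise $\FF_2[\Gamma] = \FF_2[\iota]$, a ring whose only units are $1$ and $\iota$. By the second paragraph, $\rho(G_{\QQ})$ then lies in $\Z_2[\iota] + 4\End T$. Put $T' = (1 + \iota)T + 2T$. Both $(\iota - 1)T'$ and $4T$ lie in $2T'$, so $G_{\QQ}$ preserves $T'$ and acts trivially on $T'/2T'$. Thus $h(T') = 2 > h(T)$, a contradiction.
\end{proof}

\subsection{Good grids}
Besides Chebotarev's theorem for the fixed field $K$, we need two analytic results. First, let $\omega_{\cQ}(n)$ count the prime factors of $n$ lying in a set of primes $\cQ$. By \cite[Theorem 01]{HT88}, uniformly in $\cQ$, $Z \ge 2$, and $0 \le t \le 2$,
\begin{equation}
\label{eq:HT}
\sum_{n \le Z} t^{\omega_{\cQ}(n)} \ll Z \exp\Big((t-1)\sum_{p \in \cQ,\, p \le Z} \frac1p\Big).
\end{equation}
Second, for a character $\eta: G_F \to \pm 1$ of a number field $F$ of degree $n$, let $D_{\eta}$ be $|\textup{disc}\, F|$ times the norm of the conductor of $\eta$. If $\eta$ is nontrivial, $0 < \theta \le \frac12$, and $-\theta \le \textup{Re}\, s \le 1 + \theta$, Rademacher's convexity bound \cite{Rad59} (see also \cite[Section 2]{TZ16}) gives
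\begin{equation}
\label{eq:convex}
|L(s, \eta)| \ll \zeta(1 + \theta)^n \big(D_{\eta}\,(3 + |\textup{Im}\, s|)^n\big)^{(1 + \theta - \textup{Re}\, s)/2}
\end{equation}
with an absolute implied constant.

Let $0 < \epsilon < 1/\#\Delta$ be a constant, to be chosen at the very end. We assume throughout that $H$ is large in terms of $E$ and $\epsilon$, and we put
\[\LL = \log\log H, \qquad y = \exp(\LL^6), \qquad \kappa = \frac{1}{160\, \#\Delta}.\]

\begin{defn}
Let $P < H$ have the form $y(1 + 1/\log H)^j$ with $j \in \Z_{\ge 0}$. A \emph{cell} is the set of primes in $(P, P + P/\log H]$ with a given Frobenius class in $\Delta$.

A \emph{grid} is a product $X = X_1 \times \dots \times X_N$ of distinct cells, taken up to order, together with a squarefree integer $\dsm$ having no prime factor above $y$. A point $x \in X$ stands for the twist by $d(x) = \dsm x_1 \cdots x_N$. Different grids give disjoint sets of twists. We write $P_i$ and $\delta_i \in \Delta$ for the endpoint and the class representative belonging to $X_i$. The index $i$ is \emph{large} if $\delta_i = 1$ and $\log P_i \ge (\log H)^{2/3}$.

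The grid is \emph{good} if
\begin{itemize}
\item[(G1)] $|d(x)| \le 2H$ for all $x$, and $\#X_i \ge P_i(\log H)^{-3}$ for all $i$;
\item[(G2)] $\dsm$ has at most $\epsilon\LL$ prime factors, and, for each conjugacy class $C$ of $\Delta$, the number of $i$ with $\delta_i \in C$ is within $\epsilon\LL$ of $\LL\cdot\#C/\#\Delta$;
\item[(G3)] at least $\LL/(4\#\Delta)$ indices are large.
\end{itemize}
By (G2), $N \le 2\LL$ and every class occurs. Finally, a squarefree $d$ is \emph{separating} if, for every $T$, no nonzero class in $H^1(G_{S(d)}, \ovT)$ is trivial at all primes $p > y$ dividing $d$.
\end{defn}

\begin{prop}
\label{prop:grids}
There is $c > 0$, depending on $E$ and $\epsilon$, such that all but $O_{\epsilon}(H(\log H)^{-c})$ of the squarefree $d$ with $|d| \le H$ lie in a good grid and are separating.
\end{prop}
\begin{proof}
The sum of $1/p$ over a cell is $O(1/\log H)$, so only $O(H\LL/\log H)$ of the $d$ have two prime factors in one cell. There are $O((\log H)^2)$ cells, so only $O(H/\log H)$ of the $d$ have a prime factor in a cell too small for (G1).

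Fix $\theta > 0$. Taking $t$ slightly above and slightly below $1$ in \eqref{eq:HT} shows that $\omega_{\cQ}(d)$ is within $\theta\LL$ of $\sum_{p \in \cQ,\, p \le H} 1/p$, apart from $O(H(\log H)^{-c})$ values of $d$, where $c = c(\theta) > 0$. Since $\log\log y = o(\LL)$, this and Chebotarev's theorem give (G2) and (G3). The first part of (G1) then follows from $N \le 2\LL$.

Now suppose $d$ lies in a good grid and is not separating. The offending class is unramified outside $S(\dsm)$. By \eqref{eq:res}, it yields a nontrivial quadratic character $\eta$ of some $K_T$ that is unramified outside $S(\dsm)$ and trivial at every prime dividing $d/\dsm$. For given $\dsm$ there are $O(64^{\omega(\dsm)})$ characters with this ramification, and each has $\log D_{\eta} \ll \LL^7$. Put $Z = H/|\dsm|$ and $s = 1 + 1/\log Z$. By \eqref{eq:convex} with $\theta = \LL^{-7}$,
\[\sum_{\Nm\mfp \le Z} \frac{1 - \eta(\mfp)}{\Nm\mfp} = \log \zeta_{K_T}(s) - \log L(s, \eta) + O(1) \ge \LL - O(\log\LL).\]
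Let $\cQ$ be the set of primes in $(y, Z]$ lying under some $\mfp$ with $\eta(\mfp) = -1$. A rational prime $p$ contributes at most $12/p$ to the sum above, so $\sum_{p \in \cQ} 1/p \ge \LL/13$. No prime of $\cQ$ divides $d/\dsm$. By \eqref{eq:HT} with $t = 0$, the number of such $d$ is
\[\ll \sum_{\dsm} 64^{\omega(\dsm)} \frac{H}{|\dsm|}\exp(-\LL/13) \ll H (\log y)^{64}(\log H)^{-1/13}. \qedhere\]
\end{proof}

From now on we fix a good grid $X$. The symbols $\Prob$ and $\Avg$ refer to the uniform measure on $X$ or on a product of its cells.

\section{Equidistribution of Fox derivatives}
\label{sec:symbols}

\subsection{Markings and symbols}
Let $\cP$ be the set of primes up to $2H$ outside $S_0$. For $\cP' \subseteq \cP$, let $\cG(\cP')$ be the Galois group over $\QQ$ of the maximal pro-$2$ extension of $K$ unramified outside $S_0 \cup \cP'$. Put $\cG = \cG(\cP)$ and $\cG_0 = \cG(\emptyset)$. For $d = d(x)$, the representation $\rho_d$ factors through $\cG$, as does every cocycle of $G_S$ with values in $T^d$ or $T^d/2^kT^d$.

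The group $\cG_0$ is finitely generated and independent of $H$. Lift a fixed finite set of generators to a set $\cT \subseteq \cG$ of elements fixing $\sqrt{p^*}$ for every $p \in \cP$. This is possible because any lift can be corrected by inertia elements. Let $\cF$ be the free profinite group on letters $z_{\tau}$ for $\tau \in \cT$ and $z_p$ for $p \in \cP$.

\begin{defn}
For each $p \in \cP$, choose a decomposition group $G_p \subset G_{\QQ}$, an inertia element $\sigma_p \in G_p$ generating tame inertia, and a Frobenius element $\Fr_p \in G_p$, in such a way that $\Fr_p$ maps to one of our class representatives in $\Delta$. Define
\[\pi: \cF \to \cG \quad\text{by}\quad \pi(z_{\tau}) = \tau, \quad \pi(z_p) = \sigma_p.\]
A \emph{marking} consists of these choices together with a \emph{word} $w_p \in \pi^{-1}(\Fr_p)$ for each $p \in \cP$.
\end{defn}

Words exist because $\pi$ is surjective. To see this, let $\mathcal{K}$ be the pro-$2$ group $\ker(\cG \to \Delta)$; it suffices to check surjectivity modulo the Frattini subgroup of $\mathcal{K}$. There, conjugation on $\mathcal{K}$ factors through $\Delta$. The image of $\pi$ surjects onto $\cG_0$, hence onto $\Delta$, so it contains all conjugates of the $\sigma_p$. These generate the kernel of $\cG \to \cG_0$.

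\begin{defn}
Let $\mathcal{R} = \Z_2[[\cG_0]][g_p : p \in \cP]/(g_p^2 - 1)$, with the $g_p$ central. Let $\cF$ act on $\mathcal{R}$ by left multiplication through $z_{\tau} \mapsto \tau$ and $z_p \mapsto g_p$. A cocycle on $\cF$ may be prescribed freely on the letters. For a letter $z$, the \emph{Fox derivative} $\partial_z: \cF \to \mathcal{R}$ is the cocycle equal to $1$ at $z$ and to $0$ at the other letters. There is a unique expansion
\[\partial_z(w) = \sum_{\cI \subseteq \cP} \partial_{z, \cI}(w) \prod_{p \in \cI}(g_p - 1), \qquad \partial_{z, \cI}(w) \in \Z_2[[\cG_0]].\]
Given a marking and $p, q \in \cP$, the \emph{symbol} $[\cI; q, p]$ is the image of $\partial_{z_q, \cI}(w_p)$ in $\FF_2[\Delta]$.

Define $\lk(q, p) \in \{0, 1\}$ by $\chi_{q^*}(\Fr_p) = (-1)^{\lk(q, p)}$. This is the parity of the exponent of $z_q$ in $w_p$, so it equals the augmentation of $[\emptyset; q, p]$.
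\end{defn}

For a set of indices $I$, write $x_I = \{x_i : i \in I\}$.

\begin{thm}
\label{thm:symbols}
There is a marking with the following property. Let $J = I \sqcup \{a\} \sqcup \{b\}$ be a set of indices with $k = \#I \le \LL/100$. Assume that $k = 0$ or that every index in $J$ is large. Let $\ell: \FF_2[\Delta] \to \FF_2$ be linear and nonzero. For $j \in J$, let $f_j: \prod_{i \in J} X_i \to [-1, 1]$ be a function that does not depend on $x_j$. Then
\begin{equation}
\label{eq:disc}
\Big|\Avg_x \,(-1)^{\ell([x_I;\, x_a, x_b])} \prod_{j \in J} f_j(x)\Big| \le \exp(-\LL^5).
\end{equation}
\end{thm}

\subsection{A large sieve}
We need the following estimate uniformly in the field. Lengthening a sum by raising it to a power is a familiar device; compare \cite[Section 21]{FI98} and \cite[Section 5]{Smi22a}.

\begin{lem}
\label{lem:sieve}
Let $F$ be a number field of degree at most $n$, and let $R, D, P \ge 2$. Let $\eta$ range over at most $R$ distinct characters $G_F \to \pm 1$ with $D_{\eta} \le D$, and let $\mfp$ range over at most $P$ primes of $F$ of norm at most $P$. If $m$ is an integer with $P^m \ge (RD^3(2n)!)^2$, then
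\[\sum_{\eta}\Big|\sum_{\mfp} \eta(\mfp)\Big| \ll R^{1 - 1/2m}\, P\, m^{1/2} (1 + \log P)^n\]
with an absolute implied constant.
\end{lem}
\begin{proof}
Put $Z = P^m$ and $G(\eta, \eta') = \sum_{\mfa} \eta(\mfa)\eta'(\mfa)\exp(-\Nm\mfa/Z)$, the sum being over nonzero integral ideals. With $s = 1 + 1/\log Z$, the inequality $\exp(-t) \le t^{-s}$ gives
\[G(\eta, \eta) \le Z^s\zeta(s)^n \ll Z(1 + \log Z)^n.\]
For $\eta \ne \eta'$, the Dirichlet series of $\eta(\mfa)\eta'(\mfa)$ is $L(s, \eta\eta')$ with some Euler factors at the conductors removed. On the line $s = \frac12 + it$, the removal costs a factor of at most $D^2$. Also $D_{\eta\eta'} \le D^2$, so by \eqref{eq:convex} with $\theta = \frac12$ the series is $O(D^3(3 + |t|)^{2n})$ there. The Gamma function is $O(\exp(-|t|))$ on this line, so Mellin inversion gives
\[G(\eta, \eta') \ll D^3 (2n)!\, Z^{1/2} \le Z/R.\]
The norm of a Gram matrix is at most its largest absolute row sum. Hence, for any real numbers $c_{\mfa}$,
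\[\sum_{\eta}\Big|\sum_{\Nm\mfa \le Z} c_{\mfa}\eta(\mfa)\Big|^2 \ll Z(1 + \log Z)^n \sum_{\mfa} c_{\mfa}^2.\]
Let $c_{\mfa}$ count the $m$-tuples of our primes with product $\mfa$. Then $\sum c_{\mfa}^2 \le m!\,P^m$, so
\[\sum_{\eta}\Big|\sum_{\mfp}\eta(\mfp)\Big|^{2m} \ll P^{2m} m^m (1 + \log P)^{mn}.\]
H\"older's inequality finishes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{thm:symbols}}
Apply Cauchy--Schwarz once for each $j \in I \cup \{a\}$, each time doubling $x_j$ and discarding the copies of $f_j$, as in \cite{BNS92}. The copies of $f_b$ do not involve $x_b$. So the $2^{k+1}$-th power of the left side of \eqref{eq:disc} is at most
\[B = \Avg_{x^0, x^1}\Big|\Avg_{p \in X_b} \prod_{x} (-1)^{\ell([x_I;\, x_a, p])}\Big|.\]
Here $x^0$ and $x^1$ range over $\prod_{j \in I \cup \{a\}} X_j$, and $x$ runs over the $2^{k+1}$ ways of choosing each $x_j$ from $x_j^0, x_j^1$. The quantity $B$ does not involve the $f_j$.

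We choose the marking at random. Starting from any marking, conjugate each triple $(G_p, \sigma_p, \Fr_p)$ by an independent Haar random $h_p \in G_K$. This determines $\pi$. Then choose the $w_p$ independently and uniformly in the cosets $\pi^{-1}(\Fr_p)$.

Put $n = 4^k\#\Delta$. Call a quantity \emph{negligible} if it is at most $\exp(-cn\LL^6)$ for some $c > 0$ depending only on $E$. We will show that the expectation of $B$ is negligible. There are $\exp(O(\LL))$ choices of $(I, a, b, \ell)$, so Markov's inequality will then give a marking with $B \le \exp(-2^{k+1}\LL^5)$ for all of them, as required.

Put $\Sigma = \sum_{j \in J}\log P_j \le \log 2H$. We claim that
\begin{equation}
\label{eq:sizes}
\frac{\log P_a \log P_b}{n\Sigma} \gg n\LL^6 \qquad\text{and}\qquad \log \#X_j \gg \log P_j \gg n\LL^6 \quad (j \in J).
\end{equation}
For $k = 0$ this follows from $P_j \ge y$ and (G1). Otherwise the indices are large, and it follows from $n \ll (\log H)^{1/50}$. In particular, the terms of $B$ with $x_j^0 = x_j^1$ for some $j$ have negligible total. So fix $x_i^0 \ne x_i^1$ for each $i \in I$, fix $q' = x_a^1$, and let $q = x_a^0$ range over $X_a \setminus \{q'\}$.

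\smallskip
\emph{Step 1: the product is a value of a cocycle.}
Let $F$ be obtained from $K$ by adjoining $\sqrt{p^*}$ for the $2k$ primes $p = x_i^0, x_i^1$ with $i \in I$. Then $\Delta' = \Gal(F/\QQ) = \Delta \times \{\pm 1\}^{2k}$ has order $n$, and $\FF_2[\Delta']$ is a quotient of $\mathcal{R}$. Let $\phi_q: \cF \to \FF_2[\Delta']$ be the image of $\partial_{z_q} + \partial_{z_{q'}}$. The product over $x$ in $B$ equals
\[\xi_{q, p} = (-1)^{\ell'(\phi_q(w_p))},\]
where $\ell'$ adds up the values of $\ell$ on the coefficients of the $2^k$ monomials $\prod_{i \in I}(g_{x_i} - 1)$. The functional $\ell'$ is nonzero and independent of $q$.

If $g \in \cF$ has image $\bar g \in \Delta'$ and $q'' \in \cP$ is unramified in $F$, then
\begin{equation}
\label{eq:inertia}
\phi_q(g z_{q''} g^{-1}) = \begin{cases} \bar g & \text{if } q'' \in \{q, q'\},\\ 0 & \text{otherwise.}\end{cases}
\end{equation}
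So $\phi_q$ factors through the quotient $\cF'$ of $\cF$ obtained by killing $z_p$ for all $p \in X_b$. Moreover, $\phi_q$ maps $\mathcal{N} = \ker(\cF' \to \Delta')$ homomorphically onto $\FF_2[\Delta']$.

\smallskip
\emph{Step 2: the distribution of the words.}
The map $\pi$ induces $\pi': \cF' \to \cG(\cP \setminus X_b)$, which does not depend on the $h_p$ with $p \in X_b$. The kernel of $\cG \to \cG(\cP\setminus X_b)$ is normally generated by the $\sigma_p$ with $p \in X_b$, so it is the image of $\ker(\cF \to \cF')$. It follows that $\ker\pi$ surjects onto $\ker\pi'$.

Condition on $h_p$ for all $p \notin X_b$, and on the restriction of $h_p$ to $F$ for all $p \in X_b$. This fixes $\pi'$. It also fixes a prime of $F$ over each $p \in X_b$, with Frobenius element $\gamma_p \in \Delta'$. Given $h_p$, the image of $w_p$ in $\cF'$ is uniform on the fiber of $\pi'$ over $\Fr_p$. Hence these images are conditionally independent for $p \in X_b$, and the law of each is invariant under conjugation by $\mathcal{N}$ and multiplication by $\ker \pi'$.

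For $h \in \mathcal{N}$ we have
\[\phi_q(hw_ph^{-1}) = \phi_q(w_p) + (1 - \gamma_p)\phi_q(h) \quad\text{and}\quad \phi_q(hw_p) = \phi_q(w_p) + \phi_q(h).\]
Therefore the conditional mean of $\xi_{q,p}$ is zero unless, with $\gamma = \gamma_p$,
\begin{equation}
\label{eq:galois}
\ell'\big((1 - \gamma)\FF_2[\Delta']\big) = 0 \quad\text{and}\quad \ell'\big(\phi_q(\ker\pi')\big) = 0.
\end{equation}

Suppose $(q, \gamma)$ satisfies \eqref{eq:galois}. Then $(-1)^{\ell'\circ\phi_q}$ is a character on the preimage of $\langle\gamma\rangle$ in $\cF'$, and it is trivial on $\ker\pi'$. So it defines a character $\eta_{q, \gamma}$ of the absolute Galois group of the fixed field $F^{\gamma}$. If $\gamma_p = \gamma$, the chosen prime of $F$ over $p$ lies over a prime $\mfp$ of $F^{\gamma}$ of norm $p$, and $\xi_{q,p} = \eta_{q,\gamma}(\mfp)$.

By independence, $\Avg_p \xi_{q,p}$ has conditional variance at most $1/\#X_b$. So the conditional expectation of $|\Avg_p \xi_{q,p}|$ is at most
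\begin{equation}
\label{eq:two_terms}
(\#X_b)^{-1/2} + \frac{1}{\#X_b}\sum_{\gamma}\Big|\sum_{p\,:\,\gamma_p = \gamma} \eta_{q,\gamma}(\mfp)\Big|,
\end{equation}
where $\gamma$ is restricted by \eqref{eq:galois}. The first term is negligible by \eqref{eq:sizes}.

\smallskip
\emph{Step 3: the average over $q$.}
By \eqref{eq:inertia}, $\eta_{q,\gamma}$ is ramified at some prime over $q$, and it is unramified away from $q$, $q'$, $S_0$, and the $2k$ primes defining $F$. So for fixed $\gamma$ these characters are distinct.

A field of degree $n'$ satisfies $\log|\textup{disc}| \le n'\sum_p \log(n'p)$, the sum being over its ramified primes \cite[Section 1]{Ser81}. Applied to the quadratic extension of $F^{\gamma}$ cut out by $\eta_{q,\gamma}$, this gives $\log D_{\eta_{q,\gamma}} \ll n\Sigma$. Thus Lemma \ref{lem:sieve} applies with $R = \#X_a$, $P = 2P_b$, and some $m \ll n\Sigma/\log P_b$. Using (G1), the average over $q$ of the second term in \eqref{eq:two_terms} is
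\[\ll n\,(\#X_a)^{-1/2m} (\log H)^3\, m^{1/2}(1 + \log 2H)^n = (\#X_a)^{-1/2m}\exp(O(n\LL)).\]
This is negligible by \eqref{eq:sizes}. \qed

\section{A matrix for the Selmer group}
\label{sec:matrix}

Fix a marking as in Theorem \ref{thm:symbols} and a lattice $T$. Take $x \in X$, and put $d = d(x)$ and $S = S(d)$. Write $d = d_0\prod_{p \in S \setminus S_0} p^*$. By quadratic reciprocity and the choice of $K$, neither $d_0$ nor the restrictions of $\chi_d$ to the $G_v$ with $v \in S_0$ depend on $x$.

\subsection{Equations for global cocycles}
For $A = T^d$ or $T^d/2^kT^d$, put
\[\cB(A) = A^{\cT} \oplus \bigoplus_{v \in S} Z^1(G_v, A).\]
A cocycle $\phi: G_S \to A$ gives a tuple $\big((\phi(\tau))_{\tau}, (\phi|_{G_v})_v\big)$ in $\cB(A)$, and we call such tuples \emph{global}. An arbitrary tuple $\big((s_{\tau})_{\tau}, (\phi_v)_v\big)$ defines a cocycle $f: \cF \to A$ by
\[f(z_{\tau}) = s_{\tau}, \qquad f(z_p) = \phi_p(\sigma_p) \ \text{ for } p \in S \setminus S_0, \qquad f(z_p) = 0 \ \text{ for } p \notin S.\]
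For a global tuple we have $f = \phi\circ\pi$. It therefore satisfies
\begin{alignat}{2}
f(w_p) - \phi_p(\Fr_p) &= 0 &\qquad&\text{for } p \in S \setminus S_0, \label{eq:rowp}\\
f(w) - \phi_v(\gamma) &= 0 &&\text{for } v \in S_0,\ \gamma \in G_v,\ w \in \pi^{-1}(\gamma). \label{eq:row0}
\end{alignat}

When $A = \ovT$ and all $f(z_p)$ vanish, the equations \eqref{eq:row0} are linear conditions on the space $\ovT^{\cT} \oplus \bigoplus_{v \in S_0}Z^1(G_v, \ovT)$, which has dimension $O(1)$. They do not depend on $x$. Choose a set $\cE$ of $O(1)$ triples $(v, \gamma, w)$ whose equations imply all of \eqref{eq:row0} in this situation. For every $A$, the left sides of \eqref{eq:rowp} and of the equations from $\cE$ then define a homomorphism
\[\cM: \cB(A) \to A^{S \setminus S_0} \oplus A^{\cE}.\]

\begin{lem}
\label{lem:exact}
For $A = T^d/2^kT^d$, the kernel of $\cM$ is the group of global tuples.
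\end{lem}
\begin{proof}
Take a tuple in the kernel, and suppose first that $k = 1$. By (F3) and \eqref{eq:sha}, no nonzero global class is orthogonal to all local classes at $S_0$ and all unramified classes at $S \setminus S_0$. So, by (F2), some global cocycle agrees with $\phi_p$ at $\sigma_p$ for every $p \in S \setminus S_0$. After subtracting it, all $f(z_p)$ vanish, and hence all of \eqref{eq:row0} holds.

The equations with $\gamma = 1$ show that $f$ descends to a cocycle on $\cG$, which is unramified outside $S_0$. The others show that it restricts to $\phi_v$ for $v \in S_0$. For $p \in S\setminus S_0$, it agrees with $\phi_p$ at $\sigma_p$ and, by \eqref{eq:rowp}, at $\Fr_p$. So it restricts to $\phi_p$, and the tuple is global.

For $k > 1$, the tuple comes modulo $2^{k-1}$ from a global cocycle, by induction. The obstruction in $H^2(G_S, \ovT)$ to lifting this cocycle to $A$ vanishes at every $v \in S$, since $\phi_v$ is a local lift. By (F2) and \eqref{eq:sha}, it is zero. Subtracting a global lift leaves a tuple with values in $2^{k-1}A \cong \ovT$, and the case $k = 1$ applies.
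\end{proof}

\subsection{The matrix and its null vectors}
For $v \in S$, let $\cC_v = Z^1(G_v, T^d)$, except that at $v = 2$ we keep only the cocycles whose class lies in the $\QQ_2$-span of the Kummer image. For $v \in S_0$, this is a free $\Z_2$-module of rank $O(1)$ that does not depend on $x$.

For $p \in S \setminus S_0$, we have $H^1(G_p, V^d) = 0$ and $\rho_d(\sigma_p) = -1$. So every $\phi_p \in \cC_p$ has the form
\begin{equation}
\label{eq:local}
\phi_p(g) = \tfrac12(1 - \rho_d(g))s_p, \qquad s_p = \phi_p(\sigma_p),
\end{equation}
and $\phi_p \mapsto s_p$ identifies $\cC_p$ with $T(\Fr_p)$. Restricting $\cM$ to $T^{\cT} \oplus \bigoplus_v \cC_v$ thus gives a $\Z_2$-linear map
\[M(x)\,:\ \cC = \cC_0 \oplus \bigoplus_{i=1}^N T(\delta_i) \ \longrightarrow\ \cD = \cD_0 \oplus \bigoplus_{i=1}^N T.\]
Here the $i$th summands belong to the prime $x_i$, and $\cC_0$ and $\cD_0$ collect everything else. The modules $\cC$ and $\cD$ are free and independent of $x$. By (G2), $\cC_0$ and $\cD_0$ have rank $O(\epsilon\LL)$. We make the same choices for all scalings of $T$.

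The entries of $M(x)$ are explicit. The action of $\cF$ on $T^d$ comes from $\mathcal{R}$, with $\cG_0$ acting by $\rho_{d_0}$ and with $g_p$ acting by $-1$ or $1$ according as $p$ divides $d$ or not. Since $f(w) = \sum_z \partial_z(w)f(z)$, we get
\begin{equation}
\label{eq:expand1}
f(w) = \sum_z\ \sum_{\cI \subseteq S \setminus S_0} (-2)^{\#\cI}\,\rho_{d_0}\big(\partial_{z, \cI}(w)\big) f(z).
\end{equation}
Also $\rho_d(\Fr_p) = \rho_{d_0}(\Fr_p)\prod_{q \in S \setminus S_0}(1 - 2\,\lk(q,p))$, so \eqref{eq:local} gives
\begin{equation}
\label{eq:expand2}
\phi_p(\Fr_p) = \tfrac12\big(1 - \rho_{d_0}(\Fr_p)\big)s_p + \sum_{\emptyset \ne \cI \subseteq S \setminus S_0} (-2)^{\#\cI - 1}\Big(\prod_{q \in \cI}\lk(q, p)\Big)\rho_{d_0}(\Fr_p)s_p.
\end{equation}

A $T$-valued Selmer cocycle $\psi$ gives a vector $\bs(\psi) \in \cC$ with $i$th component $\psi(\sigma_{x_i})$, and $M(x)\bs(\psi) = 0$. It gives null vectors on the other side as well.

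\begin{prop}
\label{prop:left}
Let $\psi$ be a $T$-valued Selmer cocycle for $d(x)$, and let $k \ge 1$. There is $\bu \in \Hom(\cD, \Z_2)$ with $\bu M(x) \equiv 0 \bmod 2^k$ whose $i$th component is $e(\,\cdot\,, \psi(\sigma_{x_i}))$ modulo $2$ for $1 \le i \le N$.
\end{prop}
\begin{proof}
Put $A = T^d/2^kT^d$, and define $\Psi: \cB(A) \to \Z/2^k\Z$ by
\[\Psi\big((s_{\tau})_{\tau}, (\phi_v)_v\big) = \sum_{v \in S}\inv_v(\phi_v \cup \psi),\]
identifying $2^{-k}\Z/\Z$ with $\Z/2^k\Z$. By (F2) and Lemma \ref{lem:exact}, $\Psi$ vanishes on $\ker\cM$. As $\Z/2^k\Z$ is self-injective, $\Psi = \bu\circ\cM$ for some functional $\bu$, which we lift to $\Hom(\cD, \Z_2)$.

For $\phi_v \in \cC_v$, the class $\phi_v \cup \psi \in H^2(G_v, \Z_2(1))$ is torsion by (F1). This group is $\Z_2$ for finite $v$ and $0$ for $v = \infty$, so the class vanishes. Hence $\bu M(x) \equiv 0 \bmod 2^k$.

Finally, take $t \in T$ and $p = x_i$. Consider the tuple whose only nonzero entry is the unramified cocycle $\phi_p$ with $\phi_p(\Fr_p) = 2^{k-1}t$. It has $f = 0$, so its image under $\cM$ is $-2^{k-1}t$ in row $i$ and zero elsewhere. By (F3), $\Psi$ sends it to $2^{k-1}e(t, \psi(\sigma_p))$. This determines the $i$th component of $\bu$ modulo $2$.
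\end{proof}

\section{A moment bound modulo $2$}
\label{sec:moment}

In this section $T$ is favored and $\Lambda = T^2$. An element $\Phi$ of $(\cC/2\cC)^2$ has a component $\Phi_0$ in $(\cC_0/2\cC_0)^2$ and components $\Phi_i \in \Lambda(\delta_i)/2\Lambda(\delta_i)$ for $1 \le i \le N$. Write $\ovP_i$ for the image of $\Phi_i$ in $\ovL$.

\begin{defn}
A \emph{pattern} is a $\Phi \in (\cC/2\cC)^2$ with $\ovP_i = 0$ for at least one $i \ge 1$. Let $Q(\Phi) \subseteq \ovL$ be the Galois submodule generated by $\ovP_1, \dots, \ovP_N$, and put
\[Y(\Phi) = \{x \in X \,:\, M(x) \text{ kills both entries of } \Phi \text{ modulo } 2\}.\]
The pattern is \emph{regular} if $Q(\Phi)$ is cofavored and every element of $Q(\Phi)$ equals $\ovP_i$ for at least $\kappa\LL$ large indices $i$.
\end{defn}

\begin{prop}
\label{prop:moment}
Summing over patterns, we have
\[\sum_{\Phi}\Prob(Y(\Phi)) \le \exp(O(\epsilon\LL)) \quad\text{and}\quad \sum_{\Phi \textup{ not regular}}\Prob(Y(\Phi)) \le \exp\big(-\tfrac14\kappa\LL + O(\epsilon\LL)\big).\]
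\end{prop}
\begin{proof}
Every pattern has a set $\Pi$ of at most five indices such that the $\ovP_j$ with $j \in \Pi$ include $0$ and generate $Q = Q(\Phi)$. There are $\exp(O(\epsilon\LL))$ choices for $\Pi$, $(\Phi_j)_{j \in \Pi}$, and $\Phi_0$, so we may fix them. Below, $i$ runs over the $N'$ indices outside $\Pi$, and $\Phi_i$ is subject only to $\ovP_i \in Q$. We ignore all rows of $M(x)$ except these $N'$.

By \eqref{eq:expand1} and \eqref{eq:expand2}, row $i$ of $M(x)\Phi$ is the element of $\ovL$ given by
\begin{equation}
\label{eq:row}
r_i = \tfrac12\big(1 - \rho_{d_0}(\Fr_{x_i})\big)\Phi_i + \sum_{j=1}^N [\emptyset; x_j, x_i]\,\ovP_j + \sum_{q \in S \setminus S_0}\lk(q, x_i)\,\ovP_i + r_i^0,
\end{equation}
where $r_i^0$ depends only on $x_i$ and $\Phi_0$. The probability that all $r_i$ vanish is the average of $\Avg_x(-1)^{\sum_i\lambda_i(r_i)}$ over all tuples of functionals $\lambda_i: \ovL \to \FF_2$.

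Suppose $\lambda_i(Q) \ne 0$ for some $i$. For $j \in \Pi$, define a functional on $\FF_2[\Delta]$ by $\ell_j(\delta) = \lambda_i(\delta\ovP_j + \ovP_i)$ for $\delta \in \Delta$. The vectors $\delta\ovP_j$ include $0$ and span $Q$, so some $\ell_j$ is nonzero. Since row $j$ is absent, the only part of the exponent involving both $x_i$ and $x_j$ is $\ell_j([\emptyset; x_j, x_i])$. Fixing the other coordinates and applying Theorem \ref{thm:symbols} with $k = 0$, we see that the mean over $x$ is at most $\exp(-\LL^5)$ in absolute value. The remaining tuples $(\lambda_i)$ give
\begin{equation}
\label{eq:modQ}
\Prob(Y(\Phi)) \le (\#Q)^{-N'}\,\Prob(r_i \in Q \text{ for all } i) + \exp(-\LL^5).
\end{equation}
There are $\exp(O(\LL))$ patterns, so the last term may be ignored.

Now fix $x$ and count the $(\Phi_i)_i$ for which all $r_i$ lie in $Q$. The two sums in \eqref{eq:row} always lie in $Q$. So the solutions form a product set, whose $i$th factor is empty or a coset of $\Lambda_Q(\delta_i)/2\Lambda(\delta_i)$. This group has order
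\[\frac{[\Lambda_Q(\delta_i) : 2\Lambda_Q]\,[2\Lambda_Q : 4\Lambda]}{[2\Lambda(\delta_i) : 4\Lambda]} = \#Q\cdot 2^{h(\Lambda_Q, \delta_i) - h(\Lambda, \delta_i)}.\]
By (G2), the first term on the right of \eqref{eq:modQ} therefore sums to at most
\[\prod_i 2^{h(\Lambda_Q, \delta_i) - h(\Lambda, \delta_i)} = 2^{(h(\Lambda_Q) - h(\Lambda))\LL + O(\epsilon\LL)}.\]
Lemma \ref{lem:favored} now gives the first bound. If $Q$ is not cofavored, then $h(\Lambda_Q) - h(\Lambda) \le -1/\#\Delta$, which is enough for the second.

If $i$ is large, then $\delta_i = 1$, and the $i$th factor of the product set is empty or all of $Q$. By (G3), at least $32\kappa\LL$ large indices lie outside $\Pi$, and $\#Q \le 16$. Chernoff's bound shows that the proportion of the product set in which some element of $Q$ occurs at fewer than $\kappa\LL$ large indices is at most $16\exp(-\kappa\LL/4)$. This accounts for the remaining patterns that are not regular.
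\end{proof}

\section{The distribution of $2^{\infty}$-Selmer coranks}
\label{sec:final}

\begin{defn}
A pattern $\Phi$ is \emph{controllable} if it is regular and $Q(\Phi)$ contains elements $(\alpha, 0)$ and $(\alpha', \beta)$ with $e(\alpha, \beta) \ne 0$.
\end{defn}

This is modeled on the controllable tensors of \cite{Smi25}. We first show that a typical twist of corank at least two produces such a pattern, and then that such patterns rarely lift far.

\subsection{Choosing the lattice}

\begin{prop}
\label{prop:choose}
Take $x \in X$. Suppose that $d = d(x)$ is separating, that $r_{2^{\infty}}(E^d) \ge 2$, and that, for every favored lattice, every pattern $\Phi$ with $x \in Y(\Phi)$ is regular. Then there are a favored $T$ and $T$-valued Selmer cocycles $\phi, \psi$ such that $(\bs(\phi), \bs(\psi))$ reduces to a controllable pattern.
\end{prop}
\begin{proof}
For any $T$ and any $T$-valued Selmer cocycle $\phi$,
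\begin{equation}
\label{eq:divide}
\phi(\sigma_{x_i}) \in 2T \text{ for all } i \quad\Longrightarrow\quad [\phi] \in 2U_T.
\end{equation}
Indeed, by \eqref{eq:local} the reduction of $\phi$ modulo $2$ is trivial at every $x_i$, so it is a coboundary because $d$ is separating.

Pick a nonzero class in $U$. Let $T$ be minimal under inclusion among the favored lattices for which $U_T$ contains this class. Such a $T$ exists, as there are finitely many lattices up to scaling and $U_{2T} = 2U_T$. The class does not lie in $2U_T$, and $\dim U \ge 2$. So we can choose $T$-valued Selmer cocycles $\phi, \psi$ that are independent in $U_T/2U_T$, with $\psi$ representing the chosen class.

The image of $G_{\QQ}$ in $\textup{GL}_2(\FF_2)$ is cyclic or contains an element of order $3$. By (G2), there is therefore an $i_0$ such that every vector of $\ovT$ fixed by $\delta_{i_0}$ is fixed by $G_{\QQ}$. For $s \in T(\delta_{i_0})$, the map $g \mapsto \frac12(1 - \rho_d(g))s$ is then a $T$-valued cocycle that is trivial in $U$ and equals $s$ at $\sigma_{x_{i_0}}$. Subtracting such cocycles, we may assume that $\phi$ and $\psi$ vanish at $\sigma_{x_{i_0}}$. Now any pair of $\Z_2$-combinations of $\phi$ and $\psi$ gives a pattern, and this pattern is regular by hypothesis.

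The module of the pair $(0, \psi)$ is $0 \oplus T'/2T$ for a lattice $2T \subseteq T' \subseteq T$, which is favored by Lemma \ref{lem:favored}(1). The cocycle $2\psi$ is $T'$-valued, and $2\psi(\sigma_{x_i}) \in 2T'$ for all $i$. By \eqref{eq:divide}, $[\psi] \in U_{T'}$. So $T' = T$ by minimality.

Hence the module $Q$ of the pair $(\phi, \psi)$ surjects onto the second factor $\ovT$. If $Q$ contains some $(\alpha, 0) \ne 0$, we are done. Otherwise $Q = \{(\Gamma\beta, \beta)\}$, and $\Gamma$ is idempotent by Lemma \ref{lem:favored}(2). Applying \eqref{eq:divide} to $\phi$ and $\phi - \psi$ shows that $\Gamma \ne 0, 1$. The module of the pair $(\phi, \phi + \psi)$ is then $\textup{im}\,\Gamma \oplus \ker\Gamma$. These are two distinct lines in $\ovT$, so $e$ pairs them nontrivially and this pair is controllable.
\end{proof}

\subsection{Halving}
Fix a favored $T$ and a controllable pattern $\Phi = (\bar\bs, \bar\bs')$. Call $\bar\bu \in \Hom(\cD, \FF_2)$ \emph{compatible} with $\Phi$ if, for $1 \le i \le N$, its $i$th component is the pairing under $e$ with the second entry of $\ovP_i$. There are $\exp(O(\epsilon\LL))$ compatible $\bar\bu$. Given one, let $Y_k = Y_k(\Phi, \bar\bu)$ be the set of $x \in Y(\Phi)$ for which $\bar\bu$ and $\bar\bs$ have lifts $\bu \in \Hom(\cD, \Z_2)$ and $\bs \in \cC$ with
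\begin{equation}
\label{eq:lifts}
\bu M(x) \equiv 0 \quad\text{and}\quad M(x)\bs \equiv 0 \pmod{2^k}.
\end{equation}

\begin{prop}
\label{prop:halve}
For $1 \le k \le \kappa\LL$, we have $\Prob(Y_{k+1}) \le \frac12\Prob(Y_k) + \exp(-\LL^4)$.
\end{prop}
\begin{proof}
Since $\Phi$ is controllable, we can choose large indices $a, b$ and a set $I$ of $k$ further large indices with
\[\ovP_a = (\alpha, 0), \qquad \ovP_b = (\alpha', \beta), \qquad \ovP_i = (0, 0) \ \text{ for } i \in I,\]
where $e(\alpha, \beta) \ne 0$. Put $J = I \cup \{a, b\}$. It suffices to prove the inequality with the coordinates outside $J$ held fixed.

Expand $M(x)$ using \eqref{eq:expand1} and \eqref{eq:expand2}. A term of \eqref{eq:expand1} involves only the primes in $\cI$, the prime of the letter $z$, and the prime of the row. A term of \eqref{eq:expand2} involves only the primes in $\cI$ and the prime of the row. So a term involving all $k+2$ coordinates in $J$ is divisible by $2^k$. It is divisible by $2^{k+1}$ unless it lies in a row $i \in J$ and is
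\begin{itemize}
\item the term of \eqref{eq:expand1} with $z = z_{x_j}$ and $\cI = x_{J \setminus \{i, j\}}$, for some $j \in J \setminus \{i\}$, or
\item the term of \eqref{eq:expand2} with $\cI = x_{J \setminus \{i\}}$.
\end{itemize}
Collect these terms into $2^k\Theta(x)$. Then
\[M(x) \equiv \sum_{j \in J} M_j(x) + 2^k\Theta(x) \pmod{2^{k+1}},\]
where $M_j$ is integral and does not depend on $x_j$. The functional $\bar\bu$ vanishes on every row in $J$ except row $b$, and the components of $\bar\bs$ indexed by $I$ vanish in $\ovT$. Hence
\begin{equation}
\label{eq:top}
\bar\bu\,\Theta(x)\,\bar\bs = \ell([x_I; x_a, x_b]) + e(\alpha', \beta)\prod_{j \in J \setminus \{b\}}\lk(x_j, x_b),
\end{equation}
where $\ell(\xi) = e(\xi\alpha, \beta)$. This functional is nonzero, since $\ell(1) \ne 0$.

Partition $\prod_{j \in J}X_j$ into \emph{atoms} according to the values of the $M_j(x)$ modulo $2^{k+1}$ and of the $\lk(x_j, x_b)$ with $j \in J \setminus \{b\}$. Each matrix has $O(\LL^2)$ entries, so there are $\exp(O(\LL^4))$ atoms. Since $\#J \ge 3$, each function used in this partition omits a coordinate. So the indicator function of an atom has the form $\prod_j f_j$ allowed in Theorem \ref{thm:symbols}.

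On an atom $\mathcal{A}$ we have $M(x) \equiv M_{\mathcal{A}} + 2^k\Theta(x) \bmod 2^{k+1}$ for a constant matrix $M_{\mathcal{A}}$. So $Y_k$ is a union of atoms, and on each of them one pair of lifts $\bu, \bs$ satisfies \eqref{eq:lifts} throughout. Let $\mathcal{A}$ be such an atom and take $x \in \mathcal{A} \cap Y_{k+1}$. There is $\bs^+ \equiv \bs \bmod 2\cC$ with $M(x)\bs^+ \equiv 0 \bmod 2^{k+1}$, so
\[\bu M(x)\bs = \bu M(x)\bs^+ + \bu M(x)(\bs - \bs^+) \equiv 0 \pmod{2^{k+1}}.\]
Thus $\bar\bu\,\Theta(x)\,\bar\bs \equiv 2^{-k}\bu M_{\mathcal{A}}\bs \bmod 2$. By \eqref{eq:top}, $\ell([x_I; x_a, x_b])$ is constant on $\mathcal{A} \cap Y_{k+1}$. Theorem \ref{thm:symbols} now gives
\[\Prob(\mathcal{A} \cap Y_{k+1}) \le \tfrac12\Prob(\mathcal{A}) + \exp(-\LL^5).\]
Summing over the atoms in $Y_k$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Put $k = \lfloor\kappa\LL\rfloor$. Iterating Proposition \ref{prop:halve} gives
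\[\Prob(Y_k(\Phi, \bar\bu)) \le 2^{1-k}\,\Prob(Y(\Phi)) + 2\exp(-\LL^4)\]
for every controllable $\Phi$ and compatible $\bar\bu$.

Suppose that $d(x)$ is separating and $r_{2^{\infty}}(E^{d(x)}) \ge 2$. By Propositions \ref{prop:choose} and \ref{prop:left}, there is a favored lattice for which $x$ lies either in some $Y(\Phi)$ with $\Phi$ not regular, or in some $Y_k(\Phi, \bar\bu)$ with $\Phi$ controllable and $\bar\bu$ compatible. There are $O(1)$ lattices up to scaling, $\exp(O(\LL))$ patterns for each, and $\exp(O(\epsilon\LL))$ compatible $\bar\bu$ for each pattern. By Proposition \ref{prop:moment}, the proportion of such $x$ in $X$ is at most
\[\Big(\exp\big(-\tfrac14\kappa\LL\big) + 2^{-\kappa\LL}\Big)\exp(O(\epsilon\LL)) + \exp\big(O(\LL) - \LL^4\big).\]
The implied constants do not depend on $\epsilon$. We now choose $\epsilon$, in terms of $E$ alone, so that this is at most $(\log H)^{-\kappa/5}$ for large $H$.

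The good grids give disjoint sets of integers in $[-2H, 2H]$. Summing over them and adding the exceptions from Proposition \ref{prop:grids} completes the proof.
\end{proof}

\end{document}
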